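\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\labelenumi}{(\alph{enumi})}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
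\newcommand{\fn}{\mathfrak{n}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\lw}{{\textstyle\bigwedge}}
\newcommand{\spl}{\mathrm{sp}}

\title[Noetherianity in degree at most three]{Noetherianity of isomeric and twisted commutative algebras in degree at most three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nagpal, Sam, and Snowden showed that the coordinate ring of the space of infinite isomeric matrices is equivariantly noetherian. It belongs to a short list of degree two algebras for which this property has been established. We prove that, in characteristic zero, every finitely generated isomeric algebra or twisted commutative superalgebra generated in degrees at most three is noetherian. In particular, the equations and syzygies of any functorial family of varieties of cubic forms or $3$-tensors have degrees bounded independently of the number of variables. The main tool is a descent theorem for super Grassmannians.
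\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $P$ be a polynomial functor of finite length in characteristic zero. As $V$ varies, the rings $\Sym(P(V))$ form a {\bf $\GL$-algebra}, or equivalently a twisted commutative algebra \cite{SS1}. Such an algebra is {\bf noetherian} if submodules of finitely generated modules are finitely generated, all in the category of polynomial functors. The basic open problem in the subject is whether $\Sym(P)$ is always noetherian.

This is known when $P$ has degree one \cite{Sn1,CEF}. In degree two, it has been proved one algebra at a time: for $\Sym(\Sym^2 V)$, $\Sym(\lw^2 V)$, and $\Sym(V \otimes W)$ in \cite{NSS1}, for exterior algebra analogs in \cite{NSS2}, and for $\Sym(V \oplus \lw^2 V)$ and $\Sym(V \oplus \Sym^2 V)$ in \cite{SS3}. The paper \cite{NSS3} treats the algebra $\Sym(\mathbf{U})$ of isomeric matrices, where $\mathbf{U}$ is the half tensor product of two isomeric spaces. See \cite{La,DL} for later accounts of the known cases. As far as we know, the problem has remained open for a pair of quadratic forms, and for every $P$ of degree three.

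For radical ideals, the ascending chain condition was proved for cubic forms in \cite{DES} and in general by Draisma \cite{Dr}; see also \cite{Sn2}. Noetherianity fails in positive characteristic \cite{Ga1,Ga2}.

The purpose of this paper is to solve the problem for all $P$ of degree at most three.

\subsection{Statement of results}

Our polynomial functors take values in super vector spaces, so the symmetric algebras below include exterior algebras.

\begin{theorem} \label{mainthm1}
Let $k$ be a noetherian supercommutative $\QQ$-algebra, and let $P$ be a polynomial functor of finite length and degree at most three. Then $k \otimes \Sym(P)$ is noetherian.
\end{theorem}

Recall from \cite{NSS3} that an {\bf isomeric algebra} is a commutative algebra object in the category of polynomial representations of the infinite isomeric Lie superalgebra $\mathfrak{q}$, or of a finite product of copies of $\mathfrak{q}$.

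\begin{theorem} \label{mainthm2}
Every finitely generated isomeric algebra, in any number of variables, that is generated in total degrees at most three is noetherian.
\end{theorem}

The noetherianity theorem of \cite{NSS3} is the case of $\Sym(\mathbf{U})$. Theorem~\ref{mainthm2} also covers tuples of isomeric matrices, the exterior algebra on $\mathbf{U}$, and isomeric $3$-tensors. Its proof needs no classification of ideals, and uses only equivariance for a diagonal copy of $\mathfrak{gl}_\infty$.

Our induction requires a quantitative statement. For a polynomial functor $F$, let $\rho(F)$ be the supremum of those $n$ such that some Schur functor $\bS_\lambda$ in $F$ has $\lambda_n \ge n$. This is the size of the largest Durfee square in $F$. We call a $k$-module in polynomial functors {\bf finite} if it is a quotient of $k \otimes W$ with $W$ of finite length.

\begin{theorem} \label{mainthm3}
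Let $S=k \otimes \Sym(P)$ be as in Theorem~\ref{mainthm1}, with $P(0)=0$, and let $M$ be a finitely generated $S$-module. Then $\Tor_i^S(M,k)$ is finite for all $i$, and $\rho(\Tor_i^S(M,k))=O(\sqrt{i})$.
\end{theorem}

The order of growth is optimal, as one sees by taking $P=\Sym^2$ and $M=k$.

\begin{corollary} \label{cor:geom}
Let $P$ be a finite length polynomial functor on complex vector spaces, in one or more variables, of degree at most three and with $P(0)=0$. Let $X(V) \subset P(V)^*$ be closed subschemes that are functorial in $V$. For each $i$, the degrees of the minimal $i$th syzygies of the ideal of $X(V)$ are bounded independently of $V$.
\end{corollary}

This applies to cubic forms of bounded strength and $3$-tensors of bounded slice rank. Bounded generation of the ideals of such varieties is raised as an open question in \cite{BDD}.

The proof of Theorem~\ref{mainthm3} studies a minimal counterexample $A$, for which all torsion modules are already under control. For each finitely generated module $M$, we look for a complex with good $\Tor$ groups that agrees with $M$ up to torsion. If the top degree generators of $A$ satisfy no relation, we use modules extended from lower degree. Otherwise, some linear combination of the top degree forms vanishes on a subspace of finite codimension. We show that such a subspace can be found canonically, and push forward from the Grassmannian that parametrizes it.

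One has to use super Grassmannians here, and their cohomology does not vanish in high degrees in the stable limit. The crucial step is to replace sheaf cohomology by a derived functor computed among polynomial functors. This functor has small amplitude, and it agrees with sheaf cohomology up to torsion in the cases we need.

\subsection{Relation to other work}

The plan of proving finiteness of $\Tor$ by separating torsion from generic behavior comes from \cite{NSS1}. The use of super vector spaces to understand prime ideals is due to Snowden \cite{Sn2}. Section~\ref{s:ext} is a relative, super version of his shift and embedding theorems \cite{Sn3}. Those theorems and our Lemma~\ref{lem:relation} rest on Draisma's argument \cite{Dr}. Section~\ref{s:grass} is modeled on the Kempf--Lascoux--Weyman method \cite{We} and on the use of Grassmannians in \cite{SS2}. Its main input is the calculation of syzygies by Raicu and Weyman \cite{RW}. The role of subspaces of finite codimension for cubics goes back to \cite{DES}.

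\subsection{Future work}

We do not settle the problem in degrees four and higher. The degree bound is used only in \S \ref{s:forms}: a product of forms of total degree at most three has a linear factor, whereas the square of a quadric need not. To continue by the same method, one would want a version of Proposition~\ref{prop:descent} for Grassmannians of spaces of quadrics and higher degree forms.

\subsection{Outline}

In \S \ref{s:alg}, we collect facts about domains. In \S \ref{s:tame}, we set up minimal counterexamples. We treat polynomial extensions in \S \ref{s:ext} and prove the descent theorem in \S \ref{s:grass}. We apply it to degenerate forms in \S \ref{s:forms}, and prove the main theorems in \S \ref{s:proof}.

\subsection{Notation}

The following symbols are used throughout:
\begin{description}
\item[$U_n$] the super vector space $\QQ^{n|n}$
\item[$\bV$] the union $\QQ^{\infty|\infty}$ of the $U_n$
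\item[$F_j$] the degree $j$ part of a polynomial functor $F$
\item[$\Sh_U F$] the shifted functor $V \mapsto F(U \oplus V)$
\item[$\kappa_U$] the fraction field of $A(U)_{\mathrm{red}}$, for a domain $A$
\end{description}

\section{Algebras and domains} \label{s:alg}

\subsection{Polynomial functors}

Unadorned tensor products are over $\QQ$. A {\bf polynomial functor} is a sum $F=\bigoplus_\lambda F_\lambda \otimes \bS_\lambda$, where the $F_\lambda$ are super vector spaces. With even morphisms and the usual sign rule, these form a semisimple symmetric monoidal category $\cV$. An {\bf algebra} is a commutative algebra object of $\cV$. Ideals and modules are taken in $\cV$, and elements are assumed to have pure parity.

We can evaluate $F$ on any finite dimensional super vector space $U$, and the result is functorial for even maps with coefficients in any supercommutative $\QQ$-algebra. The representation $\bS_\lambda(\QQ^{r|s})$ is non-zero exactly when $\lambda_{r+1} \le s$. In that case it is absolutely simple and determines $\lambda$ \cite{BR}. Subobjects of $F$ correspond to graded $\mathfrak{gl}(\bV)$-stable subspaces of $F(\bV)$. We write $\langle m \rangle$ for the subobject generated by an element $m$. If $F$ has degree at most $d$, then so does $\Sh_U F$, and $(\Sh_U F)_d=F_d$.

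We have $\rho(F) \le \sqrt{\deg F}$ and $\rho(F \otimes G) \le \rho(F)+\rho(G)$. For the second inequality, note that if $\bS_\nu$ occurs in $\bS_\lambda \otimes \bS_\mu$ then $\bS_\lambda(U) \otimes \bS_\mu(U')$ occurs in $\bS_\nu(U \oplus U')$.

\subsection{Nilpotence}

The following facts are due to Snowden \cite[\S\S 2--3]{Sn2}. We recall the proofs, since we allow odd multiplicity spaces.

\begin{lemma} \label{lem:nil}
Let $A$ be an algebra and $M$ an $A$-module.
\begin{enumerate}
\item If $a \in A(U)$ and $m \in M(U')$ satisfy $am=0$ in $M(U \oplus U')$, then $\langle a \rangle \langle m \rangle=0$.
\item If $a \in A(U)$ is even, $m \in M(U)$, and $am=0$, then $\langle a^n \rangle \langle m \rangle=0$ for some $n$.
\item If $L \subset A$ has finite length and every $L(U)$ consists of nilpotent elements, then $L^n=0$ for some $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply the universal linear map $U \oplus U' \to V$ and take coefficients.

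(b) Applying $u \mapsto (u,tu)$ gives $a(t)m(t)=0$ in $M(U \oplus U)[t]$, with $a(0)=a$. A power of $a$ therefore kills all coefficients of $m(t)$, and so kills $m(1)$. The diagonal is complementary to the first summand of $U \oplus U$, so (a) applies.

(c) We induct on the degree $d$ of $L$. The degree zero part of $L$ is clearly nilpotent, so assume $L_0=0$. Write $\Sh_{\QQ} L=L \oplus L'$. Since $L'$ has degree $<d$, we have $(L')^N=0$ for some $N$. Let $B$ be the subalgebra generated by $L$. The group $\GL_1$ acts on $B(\QQ \oplus V)$ with weights $<dN$, so every $\bS_\lambda$ in $B$ has $\lambda_1<dN$. Each such $\bS_\lambda$ is non-zero on $\QQ^{0|dN}$. But $B(\QQ^{0|dN})$ is generated by finitely many nilpotent elements, and so is finite dimensional. Thus $B$ has bounded degree.
\end{proof}

\subsection{Domains}

A non-zero algebra is a {\bf domain} if the product of two non-zero ideals is non-zero.

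\begin{lemma} \label{lem:domain}
A non-zero algebra $A$ is a domain if and only if every $A(U)$ has prime nilradical and no non-zero ideal of $A$ consists of nilpotent elements. In a domain, even non-nilpotent elements are non-zerodivisors.
\end{lemma}

\begin{proof}
Let $A$ be a domain. The last statement follows from Lemma~\ref{lem:nil}(b), and it implies that the nilradicals are prime. The statement about ideals follows from Lemma~\ref{lem:nil}(c). Conversely, under the stated conditions any two non-zero ideals contain non-nilpotent elements of a common $A(U)$, and the product of these is non-zero.
\end{proof}

Let $A$ be a domain. We let $\kappa$ be an algebraic closure of $\bigcup_n \kappa_{U_n}$, and call the homomorphism $A(\bV) \to \kappa$ the {\bf generic point}.

An element of a module is {\bf torsion} if it is killed by a non-zero ideal. Torsion modules form a Serre subcategory closed under direct sums. By Lemma~\ref{lem:nil}(b), a module $M$ is torsion if, for all large $n$, the localization of $M(U_n)$ at the nilradical of $A(U_n)$ vanishes.

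\begin{lemma} \label{lem:reduce}
Let $A$ be a domain, let $W$ be a polynomial functor, and let $G \subset A \otimes W$ be a non-zero subobject. Then for some $U$, the map $G(U \oplus V) \to \kappa_U \otimes W(V)$ induced by the projections to $U$ and $V$ is a non-zero map of functors of $V$.
\end{lemma}

\begin{proof}
Expand the elements of $G(\bV)$ in a basis of $W(\bV)$. The coefficients span a non-zero $\mathfrak{gl}(\bV)$-stable subspace of $A(\bV)$, so one of them is not nilpotent. Thus some $g \in G(U)$ has non-zero image in $\kappa_U \otimes W(U)$. Take $V=U$, and apply the diagonal $U \to U \oplus U$ to $g$.
\end{proof}

\section{Tame modules} \label{s:tame}

\subsection{Definitions}

From now on, $S=k \otimes \Sym(P)$, where $k$ is a noetherian supercommutative $\QQ$-algebra and $P$ has finite length with $P_0=0$. All complexes are assumed to be bounded in each polynomial degree. For a complex $M$ of $S$-modules, we write $\Tor_i(M)$ for $\Tor_i^S(M,k)$. This is the homology of the Koszul complex $\lw^\bullet P \otimes M$.

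We say that $M$ is {\bf tame} if $\Tor_i(M)$ is finite for all $i$, vanishes for $i \ll 0$, and satisfies $\rho(\Tor_i(M))=O(\sqrt{i})$ as $i \to \infty$. Tameness passes to direct summands. If two terms of an exact triangle are tame, so is the third. A tame module is finitely presented, by Nakayama's lemma.

We say that a quotient algebra $A$ of $S$ is {\bf tame} if all finitely generated $A$-modules are tame. In that case every quotient of a finitely generated $A$-module is finitely presented, so $A$ is noetherian.

Suppose that $P=P' \oplus L$, and put $S'=k \otimes \Sym(P')$. If $N$ is a tame $S'$-module, then the following $S$-modules are tame:
\begin{itemize}
\item $N \otimes \Sym(L)$, which has the same $\Tor$ groups as $N$;
\item $N$ itself, with $L$ acting by zero, whose $i$th $\Tor$ group is $\bigoplus_j \lw^j L \otimes \Tor_{i-j}^{S'}(N,k)$.
\end{itemize}

\subsection{Critical algebras}

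A quotient of $S$ is {\bf critical} if it is not tame but all of its proper quotients are.

\begin{lemma} \label{lem:critical}
A quotient of $S$ that is not tame has a critical quotient. A critical algebra is a domain, and its finitely generated torsion modules are tame.
\end{lemma}

\begin{proof}
Consider a chain of ideals $I_\alpha \subset S$ with no $S/I_\alpha$ tame, and let $I$ be its union. If $S/I$ were tame then $I$ would be finitely generated, and so equal to some $I_\alpha$. Thus Zorn's lemma gives the first statement.

Let $A$ be critical, and suppose $IJ=0$ for non-zero ideals $I$ and $J$. Since $A/I$ is tame, $I$ is finitely generated. For a finitely generated $A$-module $M$, the modules $IM$ and $M/IM$ are then finitely generated over $A/J$ and $A/I$. Hence $M$ is tame, a contradiction. So $A$ is a domain, and each finitely generated torsion module is killed by a non-zero ideal. It is therefore tame.
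\end{proof}

\begin{lemma} \label{lem:cone}
Let $A$ be critical, let $M$ be a finitely generated $A$-module, and let $C$ be a tame complex of $A$-modules in non-negative cohomological degrees. If there is a map $M \to C$ whose cone has torsion cohomology, then $M$ is tame.
\end{lemma}

\begin{proof}
Let $D$ be the cone. Then $\Tor_i(D)$ is finite for $i \le 1$, and vanishes for $i<-c$, for some $c$. We claim that $\rH^j(D)=0$ for $j>c$. If not, take the least polynomial degree $n$ in which some such $\rH^j(D)$ is non-zero, and consider the spectral sequence
\[
\lw^p P \otimes \rH^j(D) \Longrightarrow \Tor_{p-j}(D)
\]
in degree $n$. The non-zero terms with $p>0$ have $j \le c$. Thus $\rH^j(D)_n$ survives for $j>c$, a contradiction.

Let $\rH^j(D)$ be the top non-zero cohomology; note that $j \ge -1$. Then $\Tor_0(\rH^j(D))=\Tor_{-j}(D)$ is finite. So $\rH^j(D)$ is finitely generated and torsion, and hence tame. It follows that the truncation $\tau_{<j} D$ again has finite $\Tor_i$ for $i \le 1$. Repeating the argument, we find that all cohomology modules of $D$ are tame. Thus $D$ is tame, and so is $M$.
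\end{proof}

\section{Extended modules} \label{s:ext}

\subsection{Statement of results}

In this section, $C=\Sym(L)$, where $L$ has finite length and $L_0=0$. For an algebra $B$, a $(B \otimes C)$-module is {\bf extended} if it has the form $N \otimes C$ for a $B$-module $N$. Our goal is the following:

\begin{proposition} \label{prop:free}
Suppose that $P=P' \oplus L$, and that $B$ is a tame quotient of $k \otimes \Sym(P')$. Then $B \otimes C$ is not critical.
\end{proposition}

\subsection{Embedding in extended modules}

\begin{lemma} \label{lem:embed}
Let $B$ be any domain. Then $A=B \otimes C$ is a domain, and every finitely generated $A$-module $M$ admits a map to an extended module with torsion kernel.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:nil}(a), a non-zero algebra is a domain exactly when non-zero elements over $U$ and $U'$ always have non-zero product over $U \oplus U'$. This property passes from $B$ to $A$, because $C(U) \otimes C(U') \to C(U \oplus U')$ is injective.

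Write $M=(A \otimes W)/G$ with $W$ of finite length and degree $e$. We induct on $e$ and then on the length of $W_e$, allowing $B$ to vary. The case $W=0$ is trivial. If $G \subset A \otimes W_{<e}$, then $M$ is the direct sum of the extended module $A \otimes W_e$ and a quotient of $A \otimes W_{<e}$, and we are done by induction. Otherwise, Lemma~\ref{lem:reduce} gives a $U$ for which $\Sh_U G \to \kappa_U \otimes W_e$ is non-zero.

Write $\Sh_U L=L \oplus L'$. Then $\Sh_U A=B_1 \otimes C$, where $B_1=\Sh_U B \otimes \Sym(L')$. Each $B_1(V)$ is a subring of $A(U \oplus V)$, and so has prime nilradical. Let $\mathfrak{N}$ be the largest ideal of $B_1$ consisting of nilpotent elements. By Lemma~\ref{lem:domain}, $B_1/\mathfrak{N}$ is a domain. Its degree zero part is $A(U)_{\mathrm{red}}$. Inverting the non-zero elements of degree zero gives a domain $B'$ with $B'_0=\kappa_U$. Put
\[
A'=B' \otimes C, \qquad M'=A' \otimes_{\Sh_U A} \Sh_U M.
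\]
The object $M'/A'_+M'$ is the quotient of $\kappa_U \otimes \Sh_U W$ by the image of $\Sh_U G$. By the choice of $U$ and Nakayama's lemma, $M'$ is a quotient of $A' \otimes W'$, where $W'$ has finite length and degree at most $e$, and $W'_e$ is shorter than $W_e$. By induction, there is a map $M' \to N \otimes C$ whose kernel is torsion over $A'$. Regard $N$ as a $B$-module. The composite $M \to M' \to N \otimes C$ is then $A$-linear.

Suppose $m \in M(V)$ lies in its kernel. The image of $m$ in $M'$ is killed by a non-zero ideal of $A'$. That ideal contains an even non-nilpotent element of $A'(V_1)$ for some $V_1$, which we take disjoint from $V$. Clearing denominators, we get an even non-nilpotent $a \in A(U \oplus V_1)$ with $am \in I \cdot \Sh_U M$, where $I \subset \Sh_U A$ is generated by a finite length subobject of $\mathfrak{N}$. By Lemma~\ref{lem:nil}(c), there is $n \ge 0$ with $I^n \ne 0$ and $I^{n+1}=0$. Choose a non-zero $b \in I^n(V_2)$, with $V_2$ disjoint from the other spaces. Then $bam=0$. Since $a$ is a non-zerodivisor, $ba$ is a non-zero element of $A(U \oplus V_1 \oplus V_2)$. Thus $m$ is torsion, by Lemma~\ref{lem:nil}(a).
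\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
Suppose that $A=B \otimes C$ is critical. Then $A$ is a domain, and so is its subalgebra $B$. We show by induction on $e$ that a finitely generated $A$-module $M$ generated in degrees $\le e$ is tame. This will be a contradiction. For $e<0$ we have $M=0$.

Choose $\alpha \colon M \to N \otimes C$ with torsion kernel. We may take $N$ finitely generated. Now replace $N$ by the submodule generated by $N_{<e}$ and the image of
\[
M_e \to (N \otimes C)_e \to N_e.
\]
The new $N \otimes C$ still contains $\alpha(M)$. It is finitely generated because $B$ is noetherian, and so it is tame. The cokernel of $\alpha$ is now generated in degrees $<e$, and is tame by induction. Hence $\alpha(M)$ is tame, and in particular finitely presented. So $\ker(\alpha)$ is a finitely generated torsion module, and is tame as well. Thus $M$ is tame.
\end{proof}

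\section{Descent along Grassmannians} \label{s:grass}

\subsection{Functors on pairs}

Consider the category of pairs $(V,R)$ of finite dimensional vector spaces with $R \subset V$, and write $Q=V/R$. Let $\cE$ be the category of polynomial functors from pairs to super vector spaces. We regard $W \in \cV$ as the object $W(V)$ of $\cE$.

For $\cF \in \cE$, we have a bivariate polynomial functor
\[
\cF^{\spl}(R,Q)=\cF(R \oplus Q,R)=\bigoplus_{\lambda,\mu} \cF_{\lambda,\mu} \otimes \bS_\lambda(R) \otimes \bS_\mu(Q).
\]
We call $(\lambda,\mu)$ a {\bf constituent} of $\cF$ if $\cF_{\lambda,\mu} \ne 0$. Maps of split pairs are block triangular. Thus the degree in $Q$ defines a filtration of $\cF$, finite in each total degree, whose graded pieces are sums of the objects $\cF_{\lambda,\mu} \otimes \bS_\lambda(R) \otimes \bS_\mu(Q)$.

The functor $(V,R) \mapsto (V,Q)$ is left adjoint to $(R,Q) \mapsto (R \oplus Q,R)$. It follows that the exact functor $\cF \mapsto \cF^{\spl}$ has right adjoint $H \mapsto H(V,Q)$. Hence every object
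\begin{equation} \label{eq:inj}
I=\bigoplus_{\lambda,\mu} I^{\lambda,\mu} \otimes \bS_\lambda(V) \otimes \bS_\mu(Q)
\end{equation}
is injective. By ``injective'' we will always mean an object of this form.

The unit $\cF \to \cF^{\spl}(V,Q)$ is a monomorphism. Applying the same construction to its cokernel, and so on, gives an injective resolution $I^\bullet(\cF)$. Each constituent $(\lambda',\mu')$ of the cokernel satisfies $\mu' \supsetneq \mu$ for some constituent $(\lambda,\mu)$ of $\cF$ of the same total degree. This has two consequences. First, the resolution is bounded in each degree. Second, if $\mu$ contains a fixed partition for all constituents of $\cF$, then the same holds for all summands of $I^\bullet(\cF)$.

The unit is compatible with tensor products. So if $A$ is an algebra and $\cF$ is an $A$-module in $\cE$, then $I^\bullet(\cF)$ is a complex of $A$-modules.

By the adjunction, maps between injectives are built from permutations of tensor factors and the projection $V \to Q$. We can therefore evaluate objects of $\cE$ on locally split pairs of super vector bundles. Locally, this is evaluation of $\cF^{\spl}$, so it is exact.

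\subsection{Polynomial cohomology}

Fix $E=\QQ^{r|s}$, and call a partition $\mu$ {\bf visible} if $\bS_\mu(E) \ne 0$. For $I$ as in \eqref{eq:inj}, put
\[
\Gamma_E(I)=\bigoplus_{\lambda} \bigoplus_{\mu \text{ visible}} I^{\lambda,\mu} \otimes \bS_\lambda \otimes \bS_\mu \in \cV.
\]
This is a quotient of $I(V,0)$. There are no non-zero maps from a summand with invisible $\mu$ to one with visible $\mu$, so $\Gamma_E$ is an additive functor on injectives.

We define $\rR\Gamma_E$ by applying $\Gamma_E$ to injective resolutions. It commutes with $W \otimes -$ for $W \in \cV$, and it takes $A$-modules to complexes of $A$-modules. It kills any object all of whose constituents have invisible $\mu$.

Let $I_{a \times b} \subset \Sym(V \otimes W)$ be the ideal generated by $\bS_\pi(V) \otimes \bS_\pi(W)$, where $\pi=(b^a)$. By \cite{CEP}, it is the sum of the $\bS_\nu(V) \otimes \bS_\nu(W)$ with $\nu \supset \pi$. We need the following consequence of the formula in \cite[Theorem~3.1]{RW}.

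\begin{theorem}[Raicu--Weyman] \label{thm:RW}
Suppose that $\bS_\alpha(V) \otimes \bS_\beta(W)$ occurs in the $i$th $\Tor$ group of $I_{a \times b}$, in internal degree $m$. Then there is $q \ge 0$ such that $\alpha$ and $\beta$ contain the $(a+q) \times (b+q)$ rectangle and
\[
m-i \le (a+q)(b+q)-q^2-2q=ab+q(a+b-2).
\]
\end{theorem}

\begin{lemma} \label{lem:amp}
There is a constant $c$, depending only on $E$, with the following property. For all $\lambda$, $\mu$, and $j$, the object $\rR^j\Gamma_E(\bS_\lambda(R) \otimes \bS_\mu(Q))$ has finite length, has $\rho \le \rho(\bS_\lambda)+c$, and vanishes if $j>c(\rho(\bS_\lambda)+1)$.
\end{lemma}

\begin{proof}
The Schur complex $\bS_\lambda(V \to Q)$, tensored with $\bS_\mu(Q)$, is an injective resolution. After applying $\Gamma_E$, each term is a finite sum of objects $\bS_\alpha \otimes \bS_\nu$ with $\alpha \subset \lambda$ and $\nu$ visible. Since $\rho(\bS_\nu) \le r+s$, this proves the first two assertions.

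Put $a=r+1$ and $b=s+1$, and let $W$ be an auxiliary vector space. The object
\[
\lw^m(R \otimes W)=\bigoplus_{|\lambda|=m} \bS_\lambda(R) \otimes \bS_{\lambda'}(W)
\]
has an injective resolution with $j$th term $\lw^{m-j}(V \otimes W) \otimes \Sym^j(Q \otimes W)$. Here $\lambda'$ is the transposed partition. Applying $\Gamma_E$ gives the degree $m$ part of the Koszul complex of $\Sym(V \otimes W)/I_{a \times b}$. Theorem~\ref{thm:RW} now shows that
\[
\rR^j\Gamma_E(\bS_\lambda(R)) \ne 0 \quad \Longrightarrow \quad j \le ab+(r+s)\rho(\bS_\lambda).
\]

For general $\mu$, use the finite left resolution $\bS_\mu(R \to V)$ of $\bS_\mu(Q)$. Its $i$th term is a sum of objects $\bS_\alpha(R) \otimes \bS_\beta(V)$ with $|\alpha|=i$. So if $\rR^j\Gamma_E(\bS_\lambda(R) \otimes \bS_\mu(Q))$ is non-zero, there is an $i \ge 0$ with
\[
j+i \le ab+(r+s)\big(\rho(\bS_\lambda)+\sqrt{i}\big).
\]
As $(r+s)\sqrt{i}-i$ is bounded above, the last assertion follows.
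\end{proof}

For $\cF \in \cE$, let $\cF\{E\} \in \cV$ be the functor $V \mapsto \cF^{\spl}(V,E)$. Write $\Sh_E P=P(E) \oplus P^+$, where $P^+$ is the part of positive degree. Then
\[
S\{E\}=\Sh_E S=k_E \otimes \Sym(P^+), \qquad k_E=k \otimes \Sym(P(E)).
\]
The ring $k_E$ is noetherian. Tameness over $\Sh_E S$ always refers to this presentation.

\begin{proposition} \label{prop:push}
Let $\cM$ be an $S$-module in $\cE$. If $\cM\{E\}$ is tame over $\Sh_E S$, then $\rR\Gamma_E(\cM)$ is tame over $S$.
\end{proposition}

\begin{proof}
Let $\cH_i \in \cE$ be the $i$th homology of the Koszul complex $\lw^\bullet P \otimes \cM$. Then $\cH_i\{E\}$ is the Koszul homology of $\cM\{E\}$ with respect to $P(E) \oplus P^+$. It has a finite filtration by $k_E$-subquotients of the objects
\[
\lw^{i-l} P(E) \otimes \Tor_l^{\Sh_E S}(\cM\{E\},k_E), \qquad 0 \le l \le i,
\]
and it is killed by $P(E)$. It is therefore finite over $k$, with $\rho=O(\sqrt{i})$.

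Now $\cH_i\{E\}=\bigoplus (\cH_i)_{\lambda,\mu} \otimes \bS_\mu(E) \otimes \bS_\lambda$. So $\cH_i$ has finitely many constituents with visible $\mu$. Their multiplicity spaces are finitely generated over $k$, and they satisfy $\rho(\bS_\lambda)=O(\sqrt{i})$. By Lemma~\ref{lem:amp}, there is a constant $c$ such that $\rR^j\Gamma_E(\cH_i)$ is finite, has $\rho \le c\sqrt{i+1}$, and vanishes for $j>c\sqrt{i+1}$.

Since $\rR\Gamma_E$ commutes with tensoring by $\lw^p P$, there is a spectral sequence
\[
\rR^j\Gamma_E(\cH_i) \Longrightarrow \Tor_{i-j}(\rR\Gamma_E(\cM)).
\]
A term contributing to $\Tor_n$ has $i-c\sqrt{i+1} \le n$. There are no such terms for $n \ll 0$, and in general they have $i \le 2n+c'$ for a constant $c'$. The result follows.
\end{proof}

\subsection{Comparison with sheaf cohomology}

Let $U=U_n$, and let $Y=\Gr(U,E)$ be the super Grassmannian of quotients of $U$ of dimension $r|s$. Evaluating $\cF \in \cE$ on the tautological pair gives a quasi-coherent sheaf $\cF_U$ on $Y$. This sheaf vanishes for all large $n$ exactly when every constituent of $\cF$ has invisible $\mu$.

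\begin{lemma} \label{lem:sheaf}
Suppose that $n>\max(r,s)$, and let $I \in \cE$ be injective.
\begin{enumerate}
\item There is a natural isomorphism $\rH^0(Y,I_U)=\Gamma_E(I)(U)$. Hence $\rH^0(Y,\cF_U)=\rR^0\Gamma_E(\cF)(U)$ for all $\cF \in \cE$.
\item If $\mu \supset (s^r)$ for all summands of $I$, then $\rH^q(Y,I_U)=0$ for $0<q<n-\max(r,s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $E=0$ is trivial, and we may assume that $I=\bS_\mu(Q)$. The open set of surjections in $\Hom(U,E)$ is a $\GL(E)$-torsor over $Y$. On reduced spaces, its complement has codimension $n-\max(r,s)+1$. The coordinate ring $\Sym(U \otimes E^*)$ of $\Hom(U,E)$ is free over the polynomial ring in its even variables. So the open set has the same global functions, and its structure sheaf has no cohomology in the range given in (b). For $0 \le q<n-\max(r,s)$, we thus have
\[
\rH^q(Y,I_U)=\rH^q\big(\GL(E),\ \Sym(U \otimes E^*) \otimes \bS_\mu(E)\big).
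\]
For $q=0$, the Cauchy decomposition shows that this is $\bS_\mu(U)$ if $\mu$ is visible, and zero otherwise. This proves (a).

Suppose that $\mu$ is visible and contains $(s^r)$. The simple module $\bS_\mu(E)$ has highest weight $(\mu_1,\dots,\mu_r \mid \mu'_1-r,\dots,\mu'_s-r)$ \cite{BR}. After adding the Weyl vector, its pairings with the odd roots are, up to sign, the hook lengths of the boxes of $(s^r)$ in $\mu$. These are non-zero, so $\bS_\mu(E)$ is typical. By Kac's theorem \cite[Theorem~1]{Ka}, a typical simple module splits off from any finite dimensional rational module in which it is a composition factor. Thus $\bS_\mu(E)$ is injective, and so is its tensor product with any rational module. This proves (b).
\end{proof}

\subsection{The descent theorem}

Let $A$ be a critical quotient of $S$, let $\cJ \subset A$ be an ideal in the category $\cE$, and put $\cA=A/\cJ$. For each $E$ and $U$, the sheaf $\cJ_U$ defines a closed subscheme
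\[
Z_E(U) \subset \Gr(U,E) \times \Spec A(U).
\]
Let $F_E(U) \subset \Gr(U,E)_\kappa$ be its fiber over the generic point.

\begin{proposition} \label{prop:descent}
There is no $E=\QQ^{r|s}$ for which the following three conditions all hold:
\begin{enumerate}
\item $F_E(U_n)$ is a single reduced point for $n \gg 0$.
\item If $rs>0$ and $E'=\QQ^{r-1|s-1}$, then $F_{E'}(U_n)$ is empty for $n \gg 0$.
\item $\cA\{E\}$ is a tame quotient of $\Sh_E S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that the conditions hold. Let $M$ be a finitely generated $A$-module. Put $\cM=M \otimes_A \cA$, $I^\bullet=I^\bullet(\cM)$, and $C=\Gamma_E(I^\bullet)$. The complex $C$ is tame, by (c) and Proposition~\ref{prop:push}, and there is a natural map $M \to C$. We will show that its cone has torsion cohomology. Then $M$ is tame by Lemma~\ref{lem:cone}, contradicting that $A$ is critical.

Let $U=U_n$ with $n$ large, and let $Y=\Gr(U,E)$. There is a spectral sequence of $A(U)$-modules
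\[
\mathrm{E}_1^{p,q}=\rH^q(Y,I^p_U) \Longrightarrow \rH^{p+q}(Y,\cM_U),
\]
whose row $q=0$ is $C(U)$. We claim that a non-zero ideal $J \subset A$, independent of $n$, kills $\mathrm{E}_2^{p,q}$ for $0<q<n-\max(r,s)$. If $rs=0$, these groups vanish by Lemma~\ref{lem:sheaf}(b).

Suppose $rs>0$, and let $J$ be the kernel of $A \to \rR^0\Gamma_{E'}(\cA)$. By Lemma~\ref{lem:sheaf}(a), $J(U)$ is the kernel of $A(U) \to \rH^0(Z_{E'}(U),\cO)$. The image of $Z_{E'}(U)$ in $\Spec A(U)$ is closed, and it misses the generic point by (b). Thus $J \ne 0$. The object $J\cM$ gives the zero sheaf on $\Gr(U,E')$ for all large $n$. So all of its constituents have $\bS_\mu(E')=0$, that is, $\mu \supset (s^r)$. The same then holds for the summands of $I^\bullet(J\cM)$.

The multiplication map $J \otimes I^\bullet \to I^\bullet$ lifts the composite $J \otimes \cM \to J\cM \to \cM$. It is therefore homotopic to a map that factors through $I^\bullet(J\cM)$. The claim now follows from Lemma~\ref{lem:sheaf}(b).

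Let $\fn$ be the nilradical of $A(U)$. For large $n$, the ideal $J(U)$ is not contained in $\fn$. Thus
\begin{equation} \label{eq:compare}
\rH^p(C)(U)_\fn=\rH^p(Y,\cM_U)_\fn \qquad \text{for $p<n-\max(r,s)$.}
\end{equation}

The ring $\Lambda=A(U)_\fn$ is local with nilpotent maximal ideal. By (a), the base change of $Z_E(U)$ to $\Lambda$ has a single point, and its closed fiber is $\Spec \kappa_U$. By Nakayama's lemma, this base change is $\Spec(\Lambda/\mathfrak{a})$ for a proper ideal $\mathfrak{a}$. We have $\mathfrak{a}=J'(U)_\fn$, where $J'$ is the kernel of $A \to \rR^0\Gamma_E(\cA)$. As $\mathfrak{a}$ is proper for all large $n$, the ideal $J'$ consists of nilpotent elements, and so $J'=0$.

Hence $Z_E(U) \to \Spec A(U)$ is an isomorphism over $\Lambda$. The right side of \eqref{eq:compare} is therefore $M(U)_\fn$ for $p=0$, and zero for $p>0$. So each cohomology module of the cone vanishes after evaluating on $U_n$ and localizing at $\fn$, for all large $n$. It is thus torsion.
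\end{proof}

\section{Degenerate forms} \label{s:forms}

\subsection{Relations in top degree}

Suppose that $P$ has degree $d \ge 1$. For a domain $A$, put $A_{(U)}=\kappa_U \otimes_{A(U)} \Sh_U A$. The natural map $A \to A_{(U)}$ is injective. Indeed, $A_{(U)}(V)$ maps to $\kappa_{U \oplus V}$, so the kernel consists of nilpotent elements.

\begin{lemma} \label{lem:relation}
Let $A$ be a quotient of $S$ that is a domain, and let $B$ be the image of $k \otimes \Sym(P_{<d})$ in $A$. Suppose that $B \otimes \Sym(P_d) \to A$ is not injective. Then there are a space $U$, an isotypic component $L \otimes \QQ^m$ of $P_d$ with $L$ simple, and a non-zero vector $c \in \kappa_U^m$, such that $L \otimes c$ maps into the subalgebra of $A_{(U)}$ generated by elements of degree $<d$.
\end{lemma}

\begin{proof}
Put $D=B \otimes \Sym(P_d)$, and let $I$ be the kernel of $D \to A$. Differentiation with respect to $P_d$ gives a map $\partial \colon D \to A \otimes P_d$. Take a non-zero element of $I$ of least degree as a polynomial in $P_d$. This degree is positive, since $B$ embeds in $A$. Some partial derivative of the element is therefore non-zero, and does not lie in $I$. So $\partial I \ne 0$. By Lemma~\ref{lem:reduce}, the induced map $\Sh_U I \to \kappa_U \otimes P_d$ is non-zero for some $U$.

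The algebra $\Sh_U D$ is generated by $P_d$ and elements of degree $<d$. So an element $g$ of degree $d$ in $\Sh_U I$ can be written as $g_1+g_2$, where $g_1 \in D(U) \otimes P_d$ and $g_2$ is a polynomial in elements of degree $<d$. The above map sends $g$ to the image of $g_1$ in $\kappa_U \otimes P_d$. In $A_{(U)}$, we have $g_1=-g_2$. Now take a simple $\kappa_U$-subobject of the span of these images.
\end{proof}

\subsection{Forms and their ranks}

For the rest of this section, assume $d \le 3$, and fix a simple subobject $L \subset P_d$. We also make the following inductive hypothesis.
\begin{itemize}
\item[(H)] The algebra $k' \otimes \Sym(P')$ is tame whenever $k'$ is noetherian, $P'$ has degree at most $d$, and $P'_d$ is shorter than $P_d$.
\end{itemize}
Since $P^+_d=P_d$, this hypothesis is the same for $S$ and for $\Sh_E S$.

Choose a surjection $V^{\otimes d} \to L$, which may be even or odd. A field-valued point of $S(U)$ then gives a $d$-linear form on $U$ of pure parity. Let $\Phi(V)=(V^{\otimes (d-1)})^{\oplus d}$, and let $\phi \colon V \otimes \Phi(V) \to L$ be the map that inserts the vector in the $i$th position on the $i$th summand. We shift the parity of $\Phi$ if necessary, so that $\phi$ is even.

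The {\bf radical} of a form is the left kernel of the associated pairing $\phi$. Its {\bf rank} is the super dimension of the quotient by the radical. If $A$ is a quotient of $S$ that is a domain, its generic point gives the {\bf generic form} $f$ on $\bV_\kappa$.

\begin{lemma} \label{lem:rank}
The generic form of a critical algebra $A$ has infinite rank.
\end{lemma}

\begin{proof}
Suppose that $f$ has finite rank $r|s$, and put $E=\QQ^{r|s}$. Let $\cJ \subset A$ be the ideal in $\cE$ generated by $\phi(R \otimes \Phi(V))$. For large $n$, the restriction of $f$ to $U_n$ has rank $r|s$. For any $E''$, the scheme $F_{E''}(U_n)$ parametrizes subbundles of corank $\dim E''$ contained in the radical of this restriction. So conditions (a) and (b) of Proposition~\ref{prop:descent} hold. The subobject $L \subset P^+$ maps to zero in $\cA\{E\}$, so (c) holds by (H). This is a contradiction.
\end{proof}

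\begin{lemma} \label{lem:slice}
Let $A$ be a quotient of $S$ that is a domain, and suppose that $\Sym(L) \to A$ is not injective. Then $f$ vanishes on a graded subspace $N_0 \subset \bV_\kappa$ of finite codimension.
\end{lemma}

\begin{proof}
We may replace $A$ by the $\QQ$-subalgebra generated by $L$. By Lemma~\ref{lem:relation}, there is a $U$ such that the image of $L$ in $A_{(U)}$ consists of sums of products of elements of positive degree $<d$. Since $d \le 3$, each such product has a factor of degree one. The degree one part of $A_{(U)}$ is $V \otimes H$, with $H$ finite dimensional over $\kappa_U$. Write $\bV=U \oplus \bV'$. At the generic point, a basis of $H$ gives finitely many linear forms on $\bV'_\kappa$, and $f$ vanishes on their common kernel.
\end{proof}

We will use $I_{(p+1) \times (q+1)}$ as a determinantal ideal for super vector spaces.

\begin{lemma} \label{lem:det}
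Let $X$ and $X'$ be finite dimensional super vector spaces over a field $K$ of characteristic zero.
\begin{enumerate}
\item An even pairing $\psi_0 \colon X \otimes X' \to K$ satisfies the equations $I_{(p+1) \times (q+1)}$ if and only if it has rank at most $p|q$.
\item Suppose that $\psi_0$ has rank exactly $p|q$. Let $\epsilon$ be even or odd, with $\epsilon^2=0$. If an even pairing $\psi_0+\epsilon\psi_1$ over $K[\epsilon]$ satisfies these equations, then $\psi_1$ vanishes on the product of the left and right kernels of $\psi_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi=((q+1)^{p+1})$, and view a pairing $\psi$ as a map from $X$ to the dual of $X'$. The equations say that $\bS_\pi(\psi)=0$. Over $K$, this means that $\bS_\pi$ kills the image of $\psi$, which gives (a).

In (b), after a change of bases, the map is the direct sum of the identity of $K^{p|q}$ and $\epsilon\psi_2$, where $\psi_2$ is the restriction in question. Applying $\bS_\pi$, we get the direct summand $\mathrm{id} \otimes \epsilon\psi_2$, with the identity acting on $\bS_{\pi/(1)}(K^{p|q})$. This space is non-zero, so $\psi_2=0$.
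\end{proof}

\subsection{The canonical subspace}

We now reach the main result of the section.

\begin{proposition} \label{prop:degenerate}
Assume {\rm (H)}. If $A$ is a quotient of $S$ and $\Sym(L) \to A$ is not injective, then $A$ is tame.
\end{proposition}

\begin{proof}
Suppose not. Passing to a quotient, we may assume that $A$ is critical. Let $N_0$ be as in Lemma~\ref{lem:slice}. If $d \le 2$, then $f$ has finite rank, contradicting Lemma~\ref{lem:rank}. So $d=3$.

For a homogeneous vector $v \in \bV_\kappa$, let $\nu(v)$ be the largest of the total ranks of the bilinear forms
\[
f(v,-,-), \qquad f(-,v,-), \qquad f(-,-,v).
\]
Define $\nu_n(v)$ in the same way after restricting these forms to $U_n$. We extend scalars to $\kappa$ without further comment. Let $N$ be the span of the vectors with $\nu(v)<\infty$. It contains $N_0$, so it has finite codimension $r|s$. Put $E=\QQ^{r|s}$.

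The form $f|_N$ has finite rank. Indeed, choose finitely many homogeneous vectors spanning $N$ modulo $N_0$. The vectors of $N_0$ that lie in both kernels of all the associated bilinear forms make up a subspace of finite codimension, and this subspace is contained in the radical of $f|_N$. Let $p|q$ be the rank of $f|_N$, and put $b_0=p+q+2(r+s)$. Then $\nu(v) \le b_0$ for all homogeneous $v \in N$. We claim:
\begin{itemize}
\item[($*$)] Given $b$, for all large $n$, every homogeneous $v \in U_n$ with $\nu_n(v) \le b$ lies in $N$.
\end{itemize}
To see this, choose a graded complement $T$ to $N$; it lies in $U_n$ for large $n$. In each parity, the sets $\{w \in T : \nu_n(w) \le b+b_0\}$ form a descending chain of Zariski closed sets with intersection $\{0\}$. So they equal $\{0\}$ for large $n$. Applying this to the component of $v$ in $T$ proves ($*$).

Let $\cJ \subset A$ be the ideal in $\cE$ generated by the image of $I_{(p+1) \times (q+1)}$ under the map $\Sym(R \otimes \Phi(R)) \to A$ induced by $\phi$. We verify the three conditions of Proposition~\ref{prop:descent}, which will give a contradiction.

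At every field-valued point of $\cA\{E\}$, the form attached to $L \subset P^+$ has rank at most $p|q$, by Lemma~\ref{lem:det}(a). By Lemma~\ref{lem:rank}, applied to $\Sh_E S$, the algebra $\cA\{E\}$ has no critical quotient. It is therefore tame, which is condition (c).

Take $n$ large. Then $N_n=N \cap U_n$ has codimension $r|s$ in $U_n$, and $f|_{N_n}$ has rank exactly $p|q$. Let $R \subset U_n$ be a graded subspace of total codimension at most $r+s$ on which $f$ has rank at most $p|q$. Then $\nu_n \le b_0$ on the homogeneous vectors of $R$, so $R \subset N_n$ by ($*$). This proves condition (b), and shows that $N_n$ is the only point of $F_E(U_n)$.

It remains to show that the tangent space at this point is zero. A homogeneous tangent vector is a linear map $\theta \colon N_n \to T$, corresponding to the subspace $\{v+\epsilon\theta v\}$. The restriction of $f$ to this subspace is $f+\epsilon f_1$, where
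\[
f_1(u,v,w)=\pm f(\theta u,v,w) \pm f(u,\theta v,w) \pm f(u,v,\theta w).
\]
Let $N'$ be the intersection of $\ker(\theta)$ with the radical of $f|_{N_n}$. Its total codimension in $U_n$ is at most $b_0$. Take $u \in N_n$ and $v,w \in N'$. For the pairing $\phi$ on $N_n$, the vector $v$ lies in the left kernel. The element $u \otimes w$, in the second summand of $\Phi(N_n)$, lies in the right kernel. By Lemma~\ref{lem:det}(b),
\[
0=f_1(u,v,w)=\pm f(\theta u,v,w).
\]
The same argument applies with $u$ in either of the other positions. Thus $\nu_n(\theta u) \le 2b_0$ for homogeneous $u$. By ($*$), we get $\theta u \in N \cap T=0$. So $\theta=0$, and condition (a) holds.
\end{proof}

\section{Proof of the noetherianity theorem} \label{s:proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{mainthm3}]
We show that $S$ is tame, by induction on the degree $d$ of $P$ and then on the length of $P_d$, for all $k$ at once. The case $P=0$ is clear, so we may assume (H).

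Suppose that $S$ has a critical quotient $A$. The image $B$ of $k \otimes \Sym(P_{<d})$ in $A$ is tame, by (H). By Proposition~\ref{prop:free}, the map $B \otimes \Sym(P_d) \to A$ is not injective. Let $U$, $L \otimes \QQ^m=L^{(1)} \oplus \cdots \oplus L^{(m)}$, and $c$ be as in Lemma~\ref{lem:relation}.

The image of $L \otimes c$ lies in a $\QQ$-subalgebra of $A_{(U)}$ generated by a finite length object $W$ of degree $<d$. For large $n$, the even part of $L(U_n)$ has larger dimension than $W(U_n)$. Comparing growth, we see that the resulting map $\Sym(L) \to A_{(U)}$ has a non-zero kernel $\mathfrak{a}$.

Introduce even scalar variables $t_1,\dots,t_m$. Let $\tilde{A}$ be the quotient of $A[t_1,\dots,t_m]$ by the ideal generated by the image of $\mathfrak{a}$ under $\ell \mapsto \sum_j t_j \ell^{(j)}$. This algebra is graded by degree in the $t_j$; write $\tilde{A}^n$ for the $n$th piece. The injection $A \to A_{(U)}$ extends to $\tilde{A}$ by $t_j \mapsto c_j$. Since $c \ne 0$, no $\tilde{A}^n$ is a torsion $A$-module.

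Let $M$ be a finitely generated $A$-module. Let $C_n(M)$ be the \v{C}ech complex, for the standard cover of $\mathbf{P}^{m-1}$, of the $n$th twist of the sheaf associated to $M \otimes_A \tilde{A}$. It is a bounded complex of $A$-modules, and $C_n(M)=M \otimes_A C_n(A)$.

We first show that $C_n(M)$ is tame. The algebra $\tilde{A}/(t_j-1)$ of the $j$th chart is a quotient of $k[t_1/t_j,\dots,t_m/t_j] \otimes \Sym(P)$. Over this base ring, replace the generators $L^{(j)}$ by $\sum_i (t_i/t_j) L^{(i)}$. This invertible linear change does not affect Koszul complexes. The new copy of $L$ satisfies the equations $\mathfrak{a}$, so the chart algebra is tame by Proposition~\ref{prop:degenerate}. Thus the Koszul homology $\Tor_i(M \otimes_A \tilde{A})$ defines a sheaf $\mathcal{T}_i$ on $\mathbf{P}^{m-1}_k$ which is a finite sum of Schur functors with coherent coefficients, and which has $\rho=O(\sqrt{i})$. Serre's finiteness theorem and the spectral sequence
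\[
\rH^p(\mathbf{P}^{m-1}_k,\mathcal{T}_i(n)) \Longrightarrow \Tor_{i-p}(C_n(M))
\]
show that $C_n(M)$ is tame.

Now pass to the Serre quotient of the category of $A$-modules by the torsion modules. The tensor product over $A$ descends to this quotient, since $\Tor^A_i$ with a torsion module is torsion. The image $K$ of $A$ is the unit object. It is simple, because every proper quotient of $A$ is torsion. So $F=\End(K)$ is a field, and the direct sums of copies of $K$ form a subcategory that is closed under subquotients and equivalent to the category of $F$-vector spaces.

Under this equivalence, $\tilde{A}$ corresponds to a graded quotient $\tilde{F}$ of $F[t_1,\dots,t_m]$ that is non-zero in every degree, and $C_n(A)$ corresponds to its \v{C}ech complex. By Serre vanishing, this complex is a resolution of $\tilde{F}^n$ for large $n$. Fix such an $n$, and choose $e \ge 1$ monomials forming a basis of $\tilde{F}^n$. They define a map $A^{\oplus e} \to C_n(A)$, which becomes a homotopy equivalence in the Serre quotient.

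Tensoring with $M$, we get a map $M^{\oplus e} \to C_n(M)$ whose cone has torsion cohomology. By Lemma~\ref{lem:cone}, $M^{\oplus e}$ is tame, and hence so is $M$. Thus $A$ is tame, a contradiction.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem~\ref{mainthm1}]
Absorb $\Sym(P_0)$ into $k$. The algebra is then tame by Theorem~\ref{mainthm3}, and so it is noetherian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm2}]
Following \cite[\S 2]{NSS3}, view polynomial representations of $\mathfrak{q} \times \cdots \times \mathfrak{q}$ as polynomial functors of tuples of isomeric vector spaces. To such a functor $F$, associate
\[
V \mapsto F(V \otimes \CC^{1|1},\dots,V \otimes \CC^{1|1}),
\]
where the isomeric structure comes from $\CC^{1|1}$. This construction is exact, faithful, and symmetric monoidal. It preserves total degree, and it takes finite length objects to finite $\CC$-modules in $\cV$. An algebra as in the theorem thus becomes a quotient of $\CC \otimes \Sym(P)$, with $P$ of finite length and degree at most three. Finitely generated modules remain finitely generated, and strictly ascending chains of submodules remain strictly ascending. Now apply Theorem~\ref{mainthm1}.
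\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geom}]
The ideals of the $X(V)$ form an ideal $I$ of $\Sym(P)$. If there are several variables, set them equal; this is exact, faithful, and preserves total degree. By Theorem~\ref{mainthm3}, each $\Tor_i(\Sym(P)/I)$ has bounded degree. The result follows, since the Koszul complex commutes with evaluation.
\end{proof}

\end{document}
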